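\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\setlist[enumerate,1]{label=(\roman*)}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\NN}{\mathbb{N}}

\title{\textbf{On the dynamical Mordell--Lang conjecture for curves in projective varieties}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the dynamical Mordell--Lang conjecture for curves, for all endomorphisms of projective varieties in characteristic zero. No hypothesis is imposed on the map, the dimension or the singularities.
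\end{abstract}

\section{Introduction}

Varieties are integral and, unless we say otherwise, defined over $\mathbb{C}$. Closed subvarieties may have several components. The set $\NN$ contains $0$, and a single integer counts as an arithmetic progression. Given an endomorphism $f$ of $X$ and a point $x\in X(\mathbb{C})$, we write $x_n=f^n(x)$.

The dynamical Mordell--Lang conjecture of Ghioca and Tucker \cite{GT09} predicts that the return set $\{n\in\NN\mid x_n\in V\}$ of a closed subvariety $V\subseteq X$ is a finite union of arithmetic progressions. The known cases include the following.
\begin{enumerate}
\item \'Etale endomorphisms \cite{Bel06,BGT10}, and self-maps of bounded degree \cite[Remark 1.6(ii)]{XY24}.
\item Endomorphisms of $\mathbb{A}^2$ \cite{Xie17}.
\item Generic endomorphisms of $\PP^N$ \cite{Fak14}.
\item Split endomorphisms of products of curves, by the recent preprints \cite{XYZ26,Zha26}.
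\end{enumerate}
Surveys can be found in \cite{BGT16,Xie23}. For a ramified map in higher dimension, the first problem is the case $\dim V=1$, which plays the role of the Mordell conjecture. It was singled out in \cite{Xie23}.

\begin{definition}
The pair $(X,f)$ has the \emph{DML(1) property} if, for every starting point, the return set of every closed curve in $X$ is a finite union of arithmetic progressions.
\end{definition}

Two lines of work are closest to ours. Xie and Yang \cite[Theorem 1.1]{XY25} showed that a dense orbit in a projective variety meets every curve in a finite set, provided that no cohomological Lyapunov multiplier of $f$ is a root of an integer. This excludes all endomorphisms of $\PP^N$. Yang and Zheng \cite{YZ26a,YZ26b,YZ26c} studied endomorphisms of $\mathbb{A}^N$ that extend to $\PP^N$, and obtained the DML(1) property under a condition on the multiplicities at infinity. An unpublished argument concerning surfaces is reported in \cite[Remark 1.5(ii)]{YZ26c}.

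Our main result settles the question for projective varieties.

\begin{theorem}\label{main}
Let $f$ be an endomorphism of a projective variety $X$, and let $x\in X(\mathbb{C})$. Every irreducible closed curve containing infinitely many points of the orbit of $x$ is periodic. Consequently, $(X,f)$ has the DML(1) property.
\end{theorem}

The following special cases are immediate.

\begin{corollary}
\begin{enumerate}
\item Every endomorphism of $\PP^N$, and every endomorphism of $\mathbb{A}^N$ that extends to $\PP^N$, has the DML(1) property.
\item The dynamical Mordell--Lang conjecture holds for every endomorphism of a possibly singular projective surface.
\end{enumerate}
\end{corollary}

\begin{remark}
\begin{enumerate}
\item By the Lefschetz principle, Theorem \ref{main} holds over any algebraically closed field of characteristic $0$. It fails in characteristic $p$, where $(t^n,(1-t)^n)$ lies on the line $x+y=1$ exactly when $n$ is a power of $p$. See \cite{XY24} for the return sets of bounded-degree maps in that setting.
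\item We do not treat subvarieties of higher dimension, nor maps that have no extension to a projective compactification.
\end{enumerate}
\end{remark}

The proof starts, like those in \cite{Xie17,YZ26c}, by pulling back the curve. By Faltings' theorem this gives a tower of curves of genus at most one. When the tower has few branch points, or lies over a non-invertible map of $\PP^1$, we apply the $p$-adic method of \cite{BGT10,Poo14}, although $f$ is ramified. The primes are chosen as in \cite{BGKT12,BGHKST13}. In the remaining cases we show that the tower forces $f$ to preserve a new fibration, and we conclude by induction on the dimension.

The main new tool is Theorem \ref{tang}. It bounds the number of tangencies of a generic sequence of rational curves with a divisor, with a constant that does not depend on the divisor. Its proof borrows the logarithmic gain of high-order jets from Green--Griffiths and Demailly \cite{Dem11}, and the use of auxiliary functions along subsets of codimension two from McQuillan \cite{McQ98}.

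The paper is arranged as follows. Section 2 contains preparations and constructs the tower. Section 3 gives the $p$-adic arguments, and Section 4 proves the bound on tangencies. In Section 5 we show that a minimal counterexample preserves no fibration. In Section 6 we rule out such a counterexample.

\section{Preparations}

A \emph{system} is a pair $(X,f)$ in which $X$ is a normal projective variety and $f$ is a surjective, hence finite, endomorphism. The components of the ramification divisor $R_f$ are the \emph{critical} divisors. The components of $f^{-i}(R_f)$ for $i\geq0$ are \emph{precritical}, and those of $f^i(R_f)$ for $i\geq1$ are \emph{postcritical}. Recall that $R_{f^j}=\sum_{i<j}(f^i)^*R_f$.

The letter $K$ denotes a finitely generated subfield of $\mathbb{C}$ over which the objects at hand are defined. We enlarge it when convenient. Its algebraic closure $\kk\subseteq\mathbb{C}$ is countable.

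\subsection{Heights and reduction}

We use Moriwaki's heights $h_L$ on $X(\kk)$ \cite{Mor00}. They are additive and functorial up to bounded functions. For $L$ ample, only finitely many points have bounded height and bounded degree over $K$.

The map $f$ is \emph{int-amplified} if $f^*H-\lambda H$ is ample for some ample $H$ and some $\lambda>1$. This holds if and only if all eigenvalues of $f^*$ on $\mathrm{N}^1(X)_{\mathbb{R}}$ have modulus greater than $1$ \cite[Theorem 1.1]{Men20}. For such a map we have $h_H\circ f\geq\lambda h_H-O(1)$, which gives the next lemma.

\begin{lemma}\label{north}
Let $f$ be int-amplified. The iterated preimages of a set of bounded height form a set of bounded height. In particular, if $f(y_{k+1})=y_k$ for all $k\in\NN$ and the $y_k$ have bounded degree over $K$, then $y_0$ is periodic.
\end{lemma}

We spread out our data over a finitely generated ring $\Lambda$ that is smooth over $\mathbb{Z}$, has fraction field $K$, and contains $1/(\deg f)!$. The varieties extend to projective schemes, the endomorphisms to finite morphisms, and the given points to sections. We may always shrink $\mathrm{Spec}\,\Lambda$. By Hensel's lemma, every maximal ideal of $\Lambda$ is induced by an embedding of $\Lambda$ into the ring of integers $\mathcal{O}_v$ of a finite extension $K_v$ of some $\mathbb{Q}_p$. We call such an embedding a \emph{good place}.

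The next argument comes from \cite{BGHKST13}; see also \cite{Hua18}.

\begin{lemma}\label{avoid}
Let $(T,g)$ be a system and let $z\in T(K)$ have an infinite orbit. Let $O$ be a finite union of periodic cycles with $g^{-1}(O)\subseteq T(K)$. Then the orbit of $z$ avoids $O$ modulo some maximal ideal of $\Lambda$.
\end{lemma}

\begin{proof}
Put $O'=g^{-1}(O)\setminus O$. We may assume that $g^{-1}(O)=O\sqcup O'$ in every fibre. Then no point of $O'$ is periodic modulo any maximal ideal.

Fix a maximal ideal with residue field $\mathbb{F}$, and let $m=\#T(\mathbb{F})$. Then $g^{-m}(O')$ has no $\mathbb{F}$-point. Choose a finite Galois extension of $K$ over which the points of $g^{-m}(O')$ are rational, and an element $\sigma$ of a decomposition group that induces the Frobenius over $\mathbb{F}$. Then $\sigma$ fixes none of these points.

By the Chebotarev theorem for finitely generated rings \cite[Chapter 9]{Ser12}, there is a Zariski dense set of maximal ideals modulo which $g^{-m}(O')$ has no rational point. Choose one modulo which $z,\dots,g^m(z)$ avoid $O$. If the reduced orbit first entered $O$ at time $n>m$, then $g^{n-m-1}(z)$ would be a rational point of $g^{-m}(O')$.
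\end{proof}

\subsection{Factors}

\begin{definition}
A \emph{factor} of $(X,f)$ is a system $(T,g)$ with $0<\dim T<\dim X$ for which there are an integer $j\geq1$ and equivariant surjective morphisms of systems
$$(X,f^j)\longleftarrow(\widetilde X,\tilde f)\longrightarrow(T,g),$$
the left one being generically finite.
\end{definition}

We construct factors from fields, in the manner of Nakayama's Chow reduction \cite{Nak10}. Write $N=\dim X$. The following lemma is also valid with $\mathbb{C}$ in place of $\kk$.

\begin{lemma}\label{chow}
Let $L$ be an algebraic closure of $\kk(X)$ and let $\theta$ be an automorphism of $L$ extending $(f^j)^*$. Let $\kk\subsetneq M\subsetneq L$ be an algebraically closed field with $\theta(M)=M$. Then there is a factor with $\kk(\widetilde X)\subseteq L$ such that $M$ is the algebraic closure of $\kk(T)$.

In particular, an $f^*$-stable subfield of $\kk(X)$ of transcendence degree $s$, with $0<s<N$, gives a factor of dimension $s$.
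\end{lemma}

\begin{proof}
Let $y\in X(L)$ be the tautological point, so that $\theta(y)=f^j(y)$. Let $\Gamma\subseteq X_M$ be the closure of $y$ over $M$, and let $c\in\mathrm{Chow}(X)(M)$ be its Chow point. Since $y$ is generic in $X$ and $\Gamma$ is defined over $\kk(c)$, the field $M$ is algebraic over $\kk(c)$. Let $T_0$ be the closure of $c$ over $\kk$ and let $T$ be its normalization.

We have $f^j_*\Gamma=e\cdot\theta(\Gamma)$ for some $e\geq1$. Push-forward of cycles is a morphism $T\to\mathrm{Chow}(X)$ \cite[I.6.8]{Kol96}, and its image is the set $eT_0$ of $e$-fold multiples of the cycles in $T_0$. As $T$ is also the normalization of $eT_0$, we obtain a surjective morphism $g:T\to T$ with $g(c)=\theta(c)$. The closure of $(y,c)$ in $X\times T$ has dimension $N$ and is preserved by $f^j\times g$. Take $\widetilde X$ to be its normalization.
\end{proof}

Our stable fields arise as follows. A \emph{minimal relation} is an identity $\xi_1+\cdots+\xi_s=0$ with $s\geq3$ in which any $s-1$ terms are linearly independent over $\kk$. For a group $\kk^\times\subseteq\Xi\subseteq\kk(X)^\times$, let $M(\Xi)$ be the field generated over $\kk$ by the quotients $\xi_i/\xi_1$ of all minimal relations with terms in $\Xi$.

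\begin{lemma}\label{xi}
Let $E_0,E_1,\dots$ be nonzero Weil divisors defined over $K$, no two having a common component. Let $\Xi$ be a group as above that contains every function whose divisor is an integral combination of the $E_i$, and suppose that $f^*\Xi\subseteq\Xi$. Then $M(\Xi)$ is $f^*$-stable and differs from $\kk$.
\end{lemma}

\begin{proof}
Stability is clear. The class group of $X$ over $K$ is finitely generated, by the Lang--N\'eron theorem and the theorem of the base applied to a resolution. So $\Xi/\kk^\times$ has infinite rank. Take $N+1$ elements of $\Xi$ that are multiplicatively independent modulo constants. They are algebraically dependent, so their monomials satisfy a minimal relation. Its quotients are nonconstant.
\end{proof}

The idea of deriving an invariant fibration from the ramification divisor appears in the work of Meng and Zhang \cite{MZ23}. We need the following statement, which holds for arbitrary normal singularities.

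\begin{proposition}\label{amp}
If a system $(X,f)$ of dimension $N\geq2$ has infinitely many precritical divisors and no factor, then $f$ is int-amplified.
\end{proposition}

\begin{proof}
Let $\Xi$ consist of the functions whose zeros and poles are precritical. Lemma \ref{xi} applies to the Galois orbits of precritical divisors. By Lemma \ref{chow}, the field $M(\Xi)$ has transcendence degree $N$.

After replacing $f$ by an iterate, $R_f$ therefore supports the poles of $N$ algebraically independent functions. Fix a very ample $H$. By Kodaira's lemma on a resolution, a multiple of $R_f$ is linearly equivalent to $H$ plus an effective divisor. Since $R_{f^j}\geq(f^{j-1})^*R_f$, there is $\varepsilon>0$ such that
$$R_{f^j}\cdot H^{N-1}\geq2\varepsilon\,(f^j)^*H\cdot H^{N-1}\qquad(j\geq1).$$
The left side is also at least $j$.

Suppose that $f$ is not int-amplified. The Perron--Frobenius theorem for $(f^*)^{-1}$ gives a nonzero nef real class $\Theta$ with $f^*\Theta=\nu\Theta$ and $0<\nu\leq1$. Fix $t>0$. Let $\Gamma$ be a general complete intersection curve of class $H^{N-1}$, so that $X$ is smooth along $\Gamma$ and $f^j(\Gamma)$. For large $j$ we have
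$$(K_X+\varepsilon H+t\Theta)\cdot f^j_*\Gamma=\big(K_X-R_{f^j}+\varepsilon(f^j)^*H+t\nu^j\Theta\big)\cdot H^{N-1}<0.$$
By the theorem of Miyaoka and Mori \cite[II.5.8]{Kol96}, every point of $f^j(\Gamma)$ lies on a rational curve $\Gamma'$ with
$$(\varepsilon H+t\Theta)\cdot\Gamma'\leq2N\,\frac{(\varepsilon H+t\Theta)\cdot f^j_*\Gamma}{-K_X\cdot f^j_*\Gamma}<2N.$$
The curves of degree less than $2N/\varepsilon$ lie in finitely many numerical classes. Taking $t$ large, we find that a general point of $X$ lies on a curve $\Gamma'$ with $\Theta\cdot\Gamma'=0$.

Let $q:X\dashrightarrow Y$ be the nef reduction of $\Theta$ (\cite[Theorem 2.1]{BCE02}; see \cite{Leh15} for real classes). Its general fibre is proper and connected, $\Theta$ is numerically trivial on this fibre, and $q$ contracts every $\Theta$-trivial curve through a very general point. Hence $0<\dim Y<N$. The image under $f$ of a very general fibre is $\Theta$-trivial, so $q$ contracts it. Thus $\mathbb{C}(Y)$ is $f^*$-stable, and Lemma \ref{chow} produces a factor. This is a contradiction.
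\end{proof}

\subsection{The tower of a counterexample}

A \emph{counterexample} is a system $(X,f)$ of dimension $N\geq2$, together with a point $x$ whose orbit is dense and an irreducible curve $C$ containing infinitely many $x_n$.

It suffices to prove that no counterexample exists. Indeed, in Theorem \ref{main} we may replace $f$ and $x$ by suitable iterates so that the orbit closure is irreducible and the curve still contains infinitely many points of the orbit. If this closure is a curve, then the given curve is periodic. Otherwise its normalization is a counterexample. The last assertion of the theorem follows because the return set of a curve of period $l$ is stable under adding $l$.

Fix a counterexample. Put $C_0=C$ and choose successively a component $C_{k+1}$ of $f^{-1}(C_k)$ containing infinitely many $x_n$. A diagonal argument gives integers $n_1<n_2<\cdots$ such that, for each $k$, we have $x_{n_i-k}\in C_k$ for all large $i$. The curves $C_k$ are defined over $K$. They are distinct, because a periodic curve cannot meet a dense orbit.

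Let $\varphi_k:B_k\to X$ be the normalization of $C_k$. By Faltings' theorem over finitely generated fields, $B_k$ has genus at most one. The \emph{tower} is the sequence of induced maps
$$\cdots\longrightarrow B_2\longrightarrow B_1\longrightarrow B_0.$$
Each has degree at most $\deg f$, and therefore at most $2\deg f$ critical points. For large $i$, the point $x_{n_i-k}$ lifts uniquely to $b_{k,i}\in B_k(K)$, compatibly with the tower. We are free to discard finitely many levels, that is, to replace $C$ by $C_k$. For a very ample $H$ we put
$$\delta_k=\deg(B_k\to B_0),\qquad D_k=H\cdot C_k,\qquad d_k=D_k/\delta_k.$$

We take limits in $k$ along ultrafilters $\omega\in\beta\NN$. A property holds for \emph{$\omega$-most} $k$ if it holds on a member of $\omega$. The shift $S$ of $\beta\NN$ is characterized by $\lim_{S\omega}a_k=\lim_\omega a_{k+1}$. Let $\mu$ be a weak limit point of the uniform probability measures on $\{0,\dots,n-1\}$. It is $S$-invariant, and almost every $\omega$ is nonprincipal.

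Call $\omega$ \emph{generic} if, for each closed $Y\subsetneq X$ over $\kk$, we have $C_k\not\subseteq Y$ for $\omega$-most $k$.

\begin{lemma}\label{generic}
Almost every $\omega$ is generic. In particular, $\bigcup_kC_k$ is dense in $X$.
\end{lemma}

\begin{proof}
Let $Y(\omega)$ be the smallest closed set containing $C_k$ for $\omega$-most $k$. It is irreducible, and $f(Y(S\omega))=Y(\omega)$. The map $\omega\mapsto Y(\omega)$ is Borel and takes countably many values. By Poincar\'e recurrence, $Y(\omega)$ is periodic for almost every $\omega$. As it meets the dense orbit, it equals $X$.
\end{proof}

\begin{lemma}\label{transfer}
A counterexample induces counterexamples for all iterates of $f$, on all generically finite equivariant covers, and on all equivariant images of dimension at least two. An equivariant surjection onto a curve contracts no $C_k$.
\end{lemma}

\begin{proof}
For an iterate, replace $x$ by a suitable $x_i$. On a cover, lift $x$ and use a curve $C_k$ over whose generic point the cover is finite. On an image of positive dimension the orbit is dense, so its points are distinct. Hence the image of $C_k$ is a curve containing infinitely many of them.
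\end{proof}

Finally, we record a consequence of the theorem of Brownawell and Masser \cite{BM86}. Let $\xi_1+\cdots+\xi_s=0$ on a smooth projective curve of genus $\gamma$ in characteristic $0$, with no vanishing proper subsum. If all zeros and poles of the $\xi_i$ lie in a set of $n$ points, then
\begin{equation}\label{BM}
\deg(\xi_i/\xi_1)\leq s^2(n+2\gamma).
\end{equation}

\section{Towers with finitely many branch points}

Here we draw the first restrictions on a counterexample from $p$-adic analysis. The first lemma adapts Poonen's interpolation \cite{Poo14}; compare the attractors in the appendix of \cite{Xie25}.

\begin{lemma}\label{padic}
Let $v$ be a good place and let $K'$ be a finite extension of $K_v$. Then no $x_n$ lies in $\bigcap_kf^k(X(K'))$.
\end{lemma}

\begin{proof}
Suppose that $z=x_n$ does. Let $\mathcal{O}'$ be the ring of integers of $K'$. The model is projective, so all $K'$-points are integral. Their reductions modulo $p^r$ form a finite set, and hence $z$ is periodic modulo $p^r$ for every $r$.

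Put $a=p^2$ and choose $l$ with $f^l(z)\equiv z\pmod{a^2}$. Embed an affine neighbourhood of $z$ in the model into an affine space, with $z$ as the origin. On the residue class of $z$, the map $f^l$ is given by a tuple $P$ of power series over $\mathcal{O}'$. The tuple $F(Z)=a^{-1}P(aZ)$ has entries in the Tate algebra $\mathcal{O}'\langle Z\rangle$ and is linear modulo $a$. After replacing $l$ by a multiple and $F$ by the corresponding iterate, we have $F\circ F\equiv F\pmod a$.

The operator $\Phi=F^*$ on $\mathcal{O}'\langle Z\rangle$ is thus idempotent modulo $a$. Newton's iteration gives an idempotent operator $e\equiv\Phi\pmod a$ that commutes with $\Phi$. For $m\geq1$,
$$\Phi^m=\sum_{i\geq0}\binom mi(\Phi e-e)^ie+\big(\Phi(1-e)\big)^m.$$
So for each polynomial $u$ there is a power series $\alpha$, convergent on the closed unit disc, such that $u(F^m(0))=\alpha(m)+O(|a|^m)$. Periodicity modulo all $p^r$ gives $F^{m+s!}(0)\to F^m(0)$ as $s\to\infty$. Therefore $u(F^m(0))=\alpha(m)$.

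By Strassmann's theorem, the dense $f^l$-orbit of $z$ meets each proper closed subset in a finite set. Applied to $f^{-i}(C)$ for $0\leq i<l$, this is a contradiction.
\end{proof}

We call the tower \emph{finitely branched} if, after discarding finitely many levels, all the maps $B_k\to B_0$ are unramified outside one finite set $\mathfrak{S}\subseteq B_0$. We may assume $\mathfrak{S}\subseteq B_0(K)$. Consider the compatible sequences $b_k\in B_k(\kk)$ along which the ramification index of $B_k\to B_0$ is unbounded. Let $O_\infty\subseteq\varphi_0(\mathfrak{S})$ be the set of the resulting points $\varphi_0(b_0)$.

\begin{proposition}\label{accum}
If the tower is finitely branched, then at every good place the orbit of $x$ accumulates at a point of $O_\infty$.
\end{proposition}

\begin{proof}
Passing to a subsequence, we may assume that $b_{k,i}\to b_k\in B_k(K_v)$ for all $k$. Suppose that $\varphi_0(b_0)\notin O_\infty$. Then the ramification indices $e_k$ of $B_k\to B_0$ at $b_k$ are bounded by some $e$.

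Expansion in a suitably scaled local parameter $z$ at $b_0$ gives a morphism
$$\mathrm{Spec}\,\mathcal{O}_v[[z]][1/pz]\longrightarrow B_0\setminus\mathfrak{S}.$$
The pull-back of $B_k$ is finite \'etale. Its monodromy group has order prime to $p$, because each step of the tower has degree less than $p$. By Abhyankar's lemma \cite[XIII.5]{SGA1}, it splits over $\mathcal{O}'[[z^{1/m}]][1/pz]$ for some $m$ and some finite extension $\mathcal{O}'$ of $\mathcal{O}_v$. The $e_k$ sections centred at the rational point $b_k$ are permuted by the Galois group, so they form a subcover of degree $e_k$.

It follows that every $K_v$-point with $0<|z|<1$ lifts to a point of $B_k$ of degree at most $e$, for every $k$. Let $K'$ be the compositum of the finitely many extensions of $K_v$ of degree at most $e$. Then $x_{n_i}\in\bigcap_kf^k(X(K'))$ for large $i$, which contradicts Lemma \ref{padic}.
\end{proof}

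\begin{corollary}\label{first}
Every counterexample has the following properties.
\begin{enumerate}
\item All $B_k$ have genus zero, and $\delta_k\to\infty$.
\item There are infinitely many precritical divisors.
\item If there is an equivariant surjection $\pi$ onto an int-amplified system $(T,g)$ of positive dimension, then the tower is not finitely branched.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Otherwise the tower is unramified from some level on, and $O_\infty$ is empty.

(ii) Suppose that there are finitely many. Then $f$ permutes them, and their union $Y$ satisfies $f^{-1}(Y)=Y$. By purity, every $f^k$ is \'etale over the smooth locus of $X\setminus Y$. By Lemma \ref{generic}, the tower is finitely branched.

For $z\in(X\setminus Y)(\mathbb{C})$, let $G_z$ be the fundamental group of the smooth part of a small conical neighbourhood of $z$. Removing an analytic subset of codimension two from a manifold does not change its fundamental group. Hence $G_z$ is a subgroup of $G_{f(z)}$, and its index is the local degree of $f$ at $z$.

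The set of points with $G_z$ infinite is therefore equal to its own preimage, and it consists of singular points. Let $W$ be the union of its Zariski closure with $Y$. Since $f$ is open, $f^{-1}(W)=W$. Over a point $z\notin W$, the local degrees of all iterates are at most $|G_z|$. They bound the ramification indices of the tower, so $O_\infty\subseteq W$.

The orbit is dense, so $x\notin W$. We may assume that $f^{-1}(W)=W$ and $x\notin W$ modulo every maximal ideal of $\Lambda$. Then the reduced orbit never meets $W$, contrary to Proposition \ref{accum}.

(iii) Suppose that the tower is finitely branched, and let $(b_k)$ have unbounded ramification. For infinitely many $k$, the point $b_{k+1}$ is one of the at most $2\deg f$ critical points of $B_{k+1}\to B_k$. So all $b_k$ have degree at most $2\deg f$ over $K$. By Lemma \ref{north}, the set $\pi(O_\infty)$ consists of periodic points. After enlarging $K$, Lemma \ref{avoid} gives a good place at which the orbit of $\pi(x)$ stays away from them. This again contradicts Proposition \ref{accum}.
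\end{proof}

\section{Tangencies of rational curves}

No dynamics is involved in this section, and $\kk$ may be any algebraically closed field of characteristic $0$.

\begin{definition}
Let $\varphi:\PP^1\to X$ be a morphism and let $E\subseteq X$ be a closed subset not containing its image. We say that $\varphi$ is \emph{transverse} to $E$ at $b\in\varphi^{-1}(E)$ if, near $\varphi(b)$, the variety $X$ is smooth and $E$ is a smooth divisor, and $\mathrm{ord}_b\,\varphi^*E=1$. At all other points of $\varphi^{-1}(E)$ we call it \emph{tangent} to $E$. The number of these points is $\tau(\varphi,E)$.
\end{definition}

In particular, $\tau(\varphi,E)=\#\varphi^{-1}(E)$ when $E$ has codimension at least two.

\begin{theorem}\label{tang}
Let $X$ be a subvariety of a projective space and let $\varphi_k:\PP^1\to X$ be morphisms of degree $D_k\geq1$. Let $\omega$ be an ultrafilter such that no proper closed subset of $X$ contains the image of $\varphi_k$ for $\omega$-most $k$. Then there is a constant $c$ such that
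$$\lim_\omega\frac{\tau(\varphi_k,E)}{D_k}\leq c\qquad\text{for every closed subset }E\subsetneq X.$$
\end{theorem}

\subsection{The differential equations of the sequence}

Let $F$ be the ultrapower of $\kk(t)$ along $\omega$, with the derivation $\partial=d/dt$. The sequence $(\varphi_k)$ embeds $\kk(X)$ in $F$.

\begin{lemma}\label{ode}
There are a finite tuple $u=(u_i)$ in $F$, represented by polynomials of degree at most $D_k$, an integer $a\geq0$ and a nonzero $\Delta\in\kk[u]$ with the following properties. Put $A=\kk[u,1/\Delta]$, $Z=\mathrm{Spec}\,A$ and $z=(u_1,\dots,u_a)$.
\begin{enumerate}
\item The derivatives $z_i^{(j)}$ with $j\geq1$ are algebraically independent over $A$, and $\Delta u_i'\in\kk[u]$ for $i>a$.
\item For some smooth affine open $X^\circ\subseteq X$, the ring $A$ contains $\mathcal{O}(X^\circ)$ and $\partial\mathcal{O}(X^\circ)$, and $Z\to X^\circ$ is smooth.
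\end{enumerate}
\end{lemma}

\begin{proof}
Write the homogeneous coordinates of $\varphi_k$ as polynomials of degree at most $D_k$. They define finitely many elements of $F$. Choose among them a differential transcendence basis $\zeta$, over $\kk$, of the differential field that they generate. In characteristic $0$, this field is generated over $\kk(\zeta,\zeta',\dots)$ by a finite tuple $w$, consisting of the other coordinates and some of their derivatives.

For large $e\geq1$, the field $\kk(w,\zeta,\dots,\zeta^{(e)})$ contains $w'$, and the ideal of relations of $w$ over $\kk(\zeta,\zeta',\dots)$ is defined over $\kk(\zeta,\dots,\zeta^{(e)})$. Take $z=\zeta^{(e)}$ and $u=(z,\zeta,\dots,\zeta^{(e-1)},w)$. Clearing denominators and applying generic smoothness gives $\Delta$.
\end{proof}

Put $A_r=A[z_i^{(j)}\mid1\leq j\leq r]$ and $A_\infty=\bigcup_rA_r$. Then $\partial A_r\subseteq A_{r+1}$. For $\omega$-most $k$, taking $k$-th components of $u$ defines a differential homomorphism $A_\infty\to\kk[t,1/\Delta_k]$. In particular, $\varphi_k$ lifts to a map $\gamma_k$ with values in $Z$, defined on $\mathbb{A}^1$ outside the $O(D_k)$ zeros of $\Delta_k$.

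\begin{lemma}\label{miss}
Let $\Sigma\subsetneq Z$ be an irreducible closed subset with ideal $I$. Suppose that $I$ is generated at the generic point of $\Sigma$ by elements whose derivatives lie in $IA_\infty$. Then $\gamma_k$ misses $\Sigma$ for $\omega$-most $k$.
\end{lemma}

\begin{proof}
The prime ideal $IA_\infty$ is stable under $\partial$. If $\gamma_k(b)\in\Sigma$, then a fixed nonzero element of $I$ vanishes to infinite order at $b$, hence identically along $\gamma_k$. For $\omega$-most $k$ this is false.
\end{proof}

\subsection{An auxiliary differential polynomial}

\begin{proposition}\label{codim2}
There is a constant $c_0$ such that, for every closed $\Sigma\subseteq Z$ of codimension at least two, $\#\gamma_k^{-1}(\Sigma)\leq c_0D_k$ for $\omega$-most $k$.
\end{proposition}

\begin{proof}
We may enlarge $\Sigma$ so that all its components have codimension two. By Lemma \ref{miss}, we may then assume that the ideal $I$ of each component is generically generated by two elements $s,h\in\kk[u]$ with $s'\notin IA_\infty$.

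We choose an integer $r$ that is large in terms of $\Sigma$, and then let an integer $m$ tend to infinity. Put $n_0=\dim Z$ and $n=\dim A_r=n_0+ar$. The constants $\kappa,\kappa_1\geq1$ below depend only on the data of Lemma \ref{ode}.

\medskip\noindent\textbf{Step 1: the unknowns.}
Give $u_i^{(j)}$ degree $1$, order $j$ and weight $j+1$. Let $R(m)\subseteq A_r$ be the span of the monomials of weight at most $m$ in the $u_i^{(j)}$ with $j\leq r$. The Rees algebra $\bigoplus_mR(m)$ is a finitely generated graded domain of dimension $n+1$, with a nonzero element of degree one. Hence
$$\dim R(m)\sim e_r\,m^n/n!,\qquad e_r\geq((r+1)!)^{-a}.$$
The lower bound comes from the polynomial ring in $n_0$ algebraically independent $u_i$ and the $z_i^{(j)}$ with $1\leq j\leq r$.

The derivatives of $u_i$ and $1/\Delta$ are affine-linear in $z'$, with coefficients in $A$. Induction gives the following fact.
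\begin{itemize}
\item[$(*)$] A monomial of weight at most $m$ and order $o$ is a combination of monomials of order at most $o$ in $z',z'',\dots$, whose coefficients have degree $O(m)$ in $u$ and $1/\Delta$. The implied constant is independent of $r$.
\end{itemize}
Put $c_1=2(n_0+a+1)$ and $M=c_1m(\log r)/n$. Let $U\subseteq R(m)$ be spanned by the monomials of weight at most $m$ and degree at most $M$. We claim that $\dim U\geq\frac12\dim R(m)$.

If $a=0$, then $M\geq m$ and $U=R(m)$. Let $a\geq1$. The omitted monomials have order less than $m-M$. By $(*)$, their span has dimension at most
$$\kappa_1m^{n_0}\,\frac{(m-M)^{ar}}{(ar)!\,(r!)^a}.$$
Since $ar\geq n/2$, the ratio of this number to $\dim R(m)$ is at most $2\kappa_1n^{n_0}(r+1)^ar^{-c_1/2}$. This tends to $0$ as $r\to\infty$, which proves the claim.

\medskip\noindent\textbf{Step 2: two vector fields.}
Let $\partial_r$ be the derivation of $A_r$ obtained from $\partial$ by setting $z^{(r+1)}=0$, and put $V_0=\Delta\partial_r$. Let $v$ run over a finite set of generators of $\mathrm{Der}_\kk(A)$, extended to $A_r$ by $v(z_i^{(j)})=0$ for $j\geq1$. We can choose $\kappa$, and a power $\Delta^e$ depending on $r$, such that
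\begin{equation}\label{weights}
V_0R(m)\subseteq R(m+\kappa),\qquad\Delta^ev\,R(m)\subseteq R(m+\kappa r).
\end{equation}
It suffices to check this on the generators $u_i^{(j)}$. For $V_0$, the only nontrivial case is $j=r$ and $i>a$. It follows by differentiating the relation $\Delta u_i'\in\kk[u]$ exactly $r$ times. For $v$ it follows from $(*)$.

\medskip\noindent\textbf{Step 3: the vanishing conditions.}
Fix a component of $\Sigma$, with $I,s,h$ as above. Let $\mathfrak{p}=IA_r$ and $\mathcal{O}=(A_r)_\mathfrak{p}$. Put $\partial_s=\partial/s'$ and
$$w=\sum_{i=0}^{r-1}\frac{(-s)^i}{i!}\,\partial_s^ih\ \in A_{r-1}[1/s'].$$
Then $s,w$ are regular parameters of $\mathcal{O}$. The derivative of the sum telescopes:
$$\partial_rw=\partial w=s'\,\frac{(-s)^{r-1}}{(r-1)!}\,\partial_s^rh\ \in s^{r-1}\mathcal{O}.$$
Let $J_l\subseteq\mathcal{O}$ be the ideal generated by the $s^\alpha w^\beta$ with $\alpha+(r-1)\beta\geq l$. The associated graded ring is a polynomial ring in $s,w$ over the residue field.

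The derivation $V_0$ maps $J_l$ into $J_{l-1}$, and induces a nonzero multiple of $\partial/\partial s$ on the graded ring. The differentials of $s$ and $h$ are generically independent along the component, so one of the derivations $V_1=\Delta^ev$ satisfies $V_1w\notin\mathfrak{p}\mathcal{O}$. It maps $J_l$ into $J_{l-r+1}$, and induces a nonzero multiple of $\partial/\partial w$. Looking at the initial form of $P\in A_r$, we see that the conditions
\begin{equation}\label{cond}
V_0^\alpha V_1^\beta P\in\mathfrak{p}\qquad\text{whenever }\alpha+(r-1)\beta<l
\end{equation}
imply $P\in J_l$. Moreover, $\partial$ maps $J_lA_\infty$ into $J_{l-1}A_\infty$. So \eqref{cond} implies $\partial^iP\in IA_\infty$ for all $i<l$.

\medskip\noindent\textbf{Step 4: counting.}
Take $l=\lfloor m(\log r)/(4\kappa n)\rfloor$. There are at most $l^2/(r-1)$ pairs $(\alpha,\beta)$ in \eqref{cond}. By \eqref{weights}, each corresponding operator maps $R(m)$ into $R(m+2\kappa l)$.

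In the Rees algebra, $\mathfrak{p}$ defines a prime of height two that is minimal over the homogenizations of $s$ and $h$. By B\'ezout's inequality, the image of $R(m)$ in $A_r/\mathfrak{p}$ has dimension at most
$$(1+o(1))\deg s\,\deg h\cdot e_r\,\frac{m^{n-2}}{(n-2)!}.$$
Impose \eqref{cond} for all components of $\Sigma$. The number of linear conditions, divided by $\dim R(m)$, is at most
$$c_\Sigma\,\frac{l^2}{r-1}\,\frac{n^2}{m^2}\Big(1+\frac{2\kappa l}{m}\Big)^n\leq c_\Sigma\,\frac{(\log r)^2\sqrt r}{r-1},$$
where $c_\Sigma$ does not depend on $r$. For large $r$ this is less than $\frac12$. Hence some nonzero $P\in U$ satisfies all the conditions.

For $\omega$-most $k$, the component $P_k$ is a nonzero polynomial in $t$ of degree at most $MD_k$. By Step 3 it vanishes to order at least $l$ at every point of $\gamma_k^{-1}(\Sigma)$. Since $M/l\leq8\kappa c_1$, we can take $c_0=8\kappa c_1$.
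\end{proof}

\begin{proof}[Proof of Theorem \ref{tang}]
The points where $\gamma_k$ is undefined number $O(D_k)$, independently of $E$. Let $\Sigma'\subseteq Z$ be defined by the elements of the ideal of $E\cap X^\circ$ and their derivatives. At any remaining point of tangency, $\gamma_k$ meets either $\Sigma'$ or the preimage of a component of $E$ of codimension at least two.

As $Z\to X^\circ$ is smooth, it preserves codimension and reducedness under pull-back. So Lemma \ref{miss} applies to the divisorial components of $\Sigma'$, and Proposition \ref{codim2} applies to the union of everything else.
\end{proof}

\section{Systems with a factor}

From now on we consider a counterexample of minimal dimension $N$. Our goal in this section is the following statement.

\begin{proposition}\label{nofactor}
A counterexample of minimal dimension has no factor.
\end{proposition}

Suppose that $(T,g)$ is a factor. By Lemma \ref{transfer}, we may replace $X$ by $\widetilde X$ and assume that there is an equivariant surjection $\pi:X\to T$. By the same lemma and minimality, $T$ is a curve dominated by every $B_k$. So $T=\PP^1$ by Corollary \ref{first}(i). We distinguish two cases according to $q=\deg g$.

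\subsection{The case $q\geq2$}

The Riemann--Hurwitz argument below follows ideas of Pakovich \cite{Pak20}. Put $\EE_k=\kk(B_k)$ and $\zeta_k=\pi\circ\varphi_k\in\EE_k$, so that $g(\zeta_{k+1})=\zeta_k$. Let $\mathbb{T}=\bigcup_j\kk(\zeta_j)$. For $j\geq k$, let $W_{k,j}$ be the rational curve with function field $\EE_k(\zeta_j)\subseteq\EE_j$.

For fixed $k$, the degree of $\zeta_j:W_{k,j}\to T$ is nonincreasing in $j$. It eventually equals $m_k=[\EE_k\mathbb{T}:\mathbb{T}]$. For such $j$ and every $i$, the curve $W_{k,j+i}$ is the normalization of the whole fibre product of $\zeta_j$ and $g^i$. Let $P\subseteq T$ be the union of the critical values of all iterates of $g$.

Suppose that $P$ is finite. If $\zeta_j:W_{k,j}\to T$ had a branch point $\beta$ with $g^j(\beta)\notin P$, then $\zeta_{j+i}$ would be branched over the $q^i$ points of $g^{-i}(\beta)$. This is impossible once $q^i>2m_k$. So $\zeta_0:W_{k,j}\to T$ is unramified outside $P$. The tower is then finitely branched, contrary to Corollary \ref{first}(iii).

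Thus $P$ is infinite. Fix $i$ and five critical values of $g^i$. A point of $W_{k,j}$ over one of them at which $\zeta_j$ is unramified is a branch point of $W_{k,j+i}\to W_{k,j}$. There are at most $2q^i$ such points. The Riemann--Hurwitz formula for $\zeta_j$ gives
$$(5m_k-2q^i)/2\leq2m_k.$$
So the nondecreasing sequence $m_k$ is bounded. After discarding finitely many levels, we have $\EE_k\subseteq\EE_0\mathbb{T}$ for all $k$. In other words, each $B_k$ is dominated over $B_0$ by some $W_{0,j}$, and these maps are defined over $K$.

We now choose a place as in \cite{BGKT12}. Take a periodic point $\beta$ of $g$ with nonzero multiplier, and three distinct iterated preimages of $\beta$. We may assume that they are disjoint sections over $\Lambda$ and that the multiplier is a unit. The equation $u_1+u_2=1$ has only finitely many solutions in $\Lambda^\times$ \cite[Chapter 8]{Lan83}. Hence, modulo some maximal ideal, some $\pi(x_n)$ meets one of the three sections.

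At a corresponding good place $v$, the orbit of $\pi(x)$ eventually stays in the residue discs of the cycle of $\beta$. The map $g$ permutes these discs by analytic isomorphisms. Let $\sigma_j$ be the inverse of $g^j$ on their union.

We may assume that $b_{0,i}$ converges in $B_0(K_v)$. Let $\mathbb{D}$ be a closed disc around the limit that $\zeta_0$ maps into one of the residue discs. Fix $j$. For large $i$, the graph of $\sigma_j\circ\zeta_0:\mathbb{D}\to T$ contains $(b_{0,i},\pi(x_{n_i-j}))$, and this point lies on the image of $W_{0,j}$ in $B_0\times T$. So the whole graph lies on that image.

Along the graph, the fibre product of $\zeta_0$ and $g^j$ is \'etale over $B_0$, hence smooth. Thus every point of $\mathbb{D}(K_v)$ lifts to $W_{0,j}(K_v)$ for all $j$, and therefore to $B_k(K_v)$ for all $k$. This contradicts Lemma \ref{padic}.

\subsection{The case $q=1$}

Here we produce a second factor. We first compare growth rates of heights, using Galois conjugation of eigenvalues as in \cite{XY25}.

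\begin{lemma}\label{poly}
After replacing $f$ by an iterate, we have $D_k\to\infty$ and $d_{k+1}/d_k\to1$.
\end{lemma}

\begin{proof}
The Albanese morphism is equivariant and contracts the rational curve $C$. So it maps the dense orbit to a finite set, and is constant. Hence $\mathrm{Pic}(X)_\mathbb{R}=\mathrm{N}^1(X)_\mathbb{R}$. As $g$ is an automorphism, $\pi(x_n)$ has height $O(n)$. Since $\pi$ is finite on $C$, we get $h_H(x_{n_i})=O(n_i)$.

Let $V\subseteq\mathrm{N}^1(X)_\mathbb{R}$ be the $f^*$-invariant summand belonging to the eigenvalues of modulus greater than $1$. Choose heights linearly on $V$, and define $\ell_n\in V^\vee$ by $\ell_n(L)=h_L(x_n)$. Then $\ell_{n+1}=\ell_n\circ f^*+O(1)$. In a suitable norm, $\|\ell_{n+1}\|\geq\lambda\|\ell_n\|-O(1)$ with $\lambda>1$. So $\ell_n$ is either bounded or grows exponentially, and the estimate at the times $n_i$ excludes the second option. By Northcott's property on $C$, we obtain $L\cdot C=0$ for all $L\in V$.

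The minimal polynomial of $f_*$ at the class $[C]$ is monic and integral. We have just shown that its roots, which are nonzero, have modulus at most $1$. By Kronecker's theorem they are roots of unity, and after passing to an iterate they equal $1$. Then $d_k=H\cdot f_*^{-k}[C]$ is a polynomial in $k$ with positive values. Since $\delta_k\to\infty$, the lemma follows.
\end{proof}

The next proof uses invariant measures on Noetherian spaces, in the spirit of \cite{Gig14}.

\begin{lemma}\label{few}
For almost every $\omega$ and every precritical divisor $E$, we have $\lim_\omega\#\varphi_k^{-1}(E)/D_k=0$.
\end{lemma}

\begin{proof}
For a closed subset $Y\subsetneq X$ over $\kk$, put
$$\nu(Y)=\int\lim_\omega\frac{\#\varphi_k^{-1}(Y)}{D_k}\,d\mu(\omega).$$
This is finite by Lemma \ref{generic}, and it extends additively to the constructible subsets of $Y$. The scheme $Y$ has countably many points and is compact in the constructible topology. So $\nu$ is a sum of point masses at scheme points.

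We have $\#\varphi_{k+1}^{-1}(f^{-1}Y)=(\delta_{k+1}/\delta_k)\,\#\varphi_k^{-1}(Y)+O(1)$. By Lemma \ref{poly} and the invariance of $\mu$, it follows that $\nu(f^{-1}Y)=\nu(Y)$. Thus it suffices to prove $\nu(R_f)=0$.

Let $\Omega_j$ be the sheaf of relative differentials of $f^j$. We claim that
\begin{equation}\label{length}
\lim_\omega\mathrm{length}(\varphi_k^*\Omega_j)/D_k\leq c
\end{equation}
for generic $\omega$, with $c$ independent of $j$ and $\omega$. Fix a presentation
$$\mathcal{O}(-bH)^{\oplus m}\longrightarrow\mathcal{O}(-aH)^{\oplus l}\longrightarrow\Omega_X\longrightarrow0,\qquad a,b>0.$$
It shows that $\varphi_k^*\Omega_X$, torsion included, has degree at most $blD_k$. The kernel of $\varphi_k^*\Omega_X\to\varphi_k^*\Omega_j$ has rank $N$ and is a quotient of $(f^j\varphi_k)^*\mathcal{O}(-aH)^{\oplus l}$. So its degree is at least $-aND_kd_{k-j}/d_k$. Lemma \ref{poly} now gives \eqref{length}.

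Suppose that a scheme point $\eta\in R_f$ has positive mass. The support of $\Omega_j$ contains $f^{-i}(R_f)$ for $i<j$, so $\nu(\bigcup_if^{-i}(R_f))\leq c$. The sets $f^{-i}(\eta)$ all have mass $\nu(\{\eta\})$, and hence cannot be pairwise disjoint. So $\eta$ is periodic.

Consequently, the number of components of $R_{f^j}$ through $\eta$, counted with multiplicity, tends to infinity. The completion of $\mathcal{O}_{X,\eta}$ is a normal domain, so in it the decreasing ideals of the $R_{f^j}$ have intersection zero. By Chevalley's lemma, for each $s$ they are eventually contained in $\mathfrak{m}_\eta^s$. The zeroth Fitting ideal of $\Omega_j$ is contained in the ideal of $R_{f^j}$, and it computes the length of $\varphi_k^*\Omega_j$ at each point. Therefore \eqref{length} gives $s\,\nu(\{\eta\})\leq c$ for every $s$, which is absurd.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{nofactor}]
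Since $g$ is an automorphism, a precritical divisor contained in a fibre of $\pi$ is a multiple component of that fibre. There are only finitely many such components. By Corollary \ref{first}(ii), infinitely many precritical divisors dominate $T$.

Let $\Xi$ be the group of functions whose zeros and poles lie on these horizontal precritical divisors. By Lemma \ref{xi}, the field $M(\Xi)$ is $f^*$-stable and contains a nonconstant element of $\Xi$. Such an element has a horizontal zero, so it is not algebraic over $\kk(T)$.

Take a generic $\omega$ as in Lemma \ref{few}. By \eqref{BM}, every $\xi\in M(\Xi)$ satisfies $\deg(\xi\circ\varphi_k)=o(D_k)$ along $\omega$. The same then holds for every function algebraic over $M(\Xi)$. It cannot hold for all the coordinate functions of $X$. So $M(\Xi)$ has transcendence degree less than $N$.

Lemma \ref{chow}, with $j=1$, now gives a factor $(T',g')$. By minimality and subsection 5.1, $T'$ is a curve and $g'$ is an automorphism. The associated cover $\widetilde X$ surjects equivariantly onto $T\times T'$. By Lemma \ref{transfer}, the automorphism $g\times g'$ carries a counterexample. This contradicts Corollary \ref{first}(ii).
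\end{proof}

\section{Systems without factors}

We keep the minimal counterexample. By Proposition \ref{nofactor}, Corollary \ref{first}(ii) and Proposition \ref{amp}, the map $f$ is int-amplified. Choose $H$ and $\lambda>1$ such that $f^*H-\lambda H$ is ample. The projection formula gives $d_{k+1}\leq d_k/\lambda$. It also shows that $d_{k+1}/d_k$ and $D_{k+1}/D_k$ lie between two positive constants. As $\delta_n=D_n/d_n\geq\lambda^n/d_0$, the definition and invariance of $\mu$ give
\begin{equation}\label{growth}
\int\lim_\omega\log(\delta_{k+j}/\delta_k)\,d\mu(\omega)\geq j\log\lambda\qquad(j\geq1).
\end{equation}
We shall bound the integrand independently of $j$.

\subsection{Three lemmas on the tower}

\begin{lemma}\label{wander}
We have $D_k\to\infty$, and some critical divisor is not preperiodic.
\end{lemma}

\begin{proof}
The curve $C_0$ has infinitely many $\kk$-points of bounded height. By Lemma \ref{north}, so does every $C_k$, with a bound independent of $k$. Suppose that $D_k=D$. The space of forms of degree $D$ vanishing on $C_k$ is defined over $K$ and determines $C_k$. It equals the space of forms vanishing at any $D^2+1$ points of $C_k$, so its Pl\"ucker point has bounded height. The $C_k$ are distinct, and hence $D_k=D$ for only finitely many $k$.

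By purity, all iterates of $f$ are \'etale over the smooth points outside the postcritical divisors. If there were only finitely many such divisors, the tower would be finitely branched by Lemma \ref{generic}. This contradicts Corollary \ref{first}(iii) with $T=X$.
\end{proof}

Theorem \ref{tang} is used only in the next lemma. Recurrence improves its unspecified constant to zero.

\begin{lemma}\label{flat}
For almost every $\omega$, we have $\lim_\omega\tau(\varphi_k,E)/D_k=0$ for each closed $E\subsetneq X$ over $\kk$ that contains no postcritical divisor.
\end{lemma}

\begin{proof}
Let $c(\omega)$ be the supremum of $\lim_\omega\tau(\varphi_k,E)/D_k$ over the countably many closed $E\subsetneq X$. This Borel function is finite almost everywhere by Theorem \ref{tang}. By Poincar\'e recurrence, for almost every $\omega$ there is $c$ such that $c(S^j\omega)<c$ for infinitely many $j$. Fix such a $j$.

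The map $f^j$ is \'etale over a neighbourhood of $E\setminus\Sigma$, for some closed $\Sigma$ of codimension at least two. Suppose that $\varphi_k$ is tangent to $E$ at $b$, and that $b$ is not one of the $O(1)$ branch points of $B_{k+j}\to B_k$. At each of the $\delta_{k+j}/\delta_k$ points over $b$, the map $\varphi_{k+j}$ is tangent to $f^{-j}(E)$ or to $f^{-j}(\Sigma)$. So for $\omega$-most $k$,
$$\tau(\varphi_k,E)\leq2cD_{k+j}\,\delta_k/\delta_{k+j}+O(1)\leq2c\lambda^{-j}D_k+O(1).$$
Divide by $D_k$, pass to the limit along $\omega$, and let $j\to\infty$.
\end{proof}

Let $\EE_k=\kk(B_k)$, and let $\overline{\EE}$ be an algebraic closure of $\bigcup_k\EE_k$. Let $y_k\in X(\EE_k)$ be the generic point of $C_k$. Thus $\EE_k=\kk(y_k)$ and $f(y_{k+1})=y_k$. For generic $\omega$, the sequence $(y_k)$ is a generic point $y_\omega$ of $X$ with coordinates in the ultrapower of $\overline{\EE}$. Let $L_\omega$ be the algebraic closure of $\kk(y_\omega)$ in this ultrapower.

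If $\xi$ lies in a finite extension $\EE'$ of $\EE_0$, let $\|\xi\|$ be its degree on the corresponding curve, divided by $[\EE':\EE_0]$. This is the usual geometric height on $\overline{\EE}$. Put
$$M_\omega=\{(\xi_k)\in L_\omega\mid\lim_\omega\|\xi_k\|/d_k=0\}.$$
This is an algebraically closed subfield. It differs from $L_\omega$, because $y_k$ has height $d_k$.

\begin{lemma}\label{small}
For almost every $\omega$, we have $M_\omega=\kk$.
\end{lemma}

\begin{proof}
Let $s\geq1$, and let $Y\subseteq X\times\mathbb{A}^s$ be an irreducible subvariety of dimension $N$ that dominates both factors. Let $\mathcal{U}_Y$ be the set of generic $\omega$ such that $(y_\omega,\xi)\in Y$ for some $\xi\in M_\omega^s$. It is Borel, because the condition says that the least height of a point of $Y$ over $y_k$ is $o(d_k)$ in the $\mathbb{A}^s$-coordinates. The field $M_\omega$ has transcendence degree at least $s$ exactly when $\omega$ lies in one of these countably many sets.

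Suppose that the lemma fails, and take $s$ maximal such that some $\mathcal{U}_Y$ has positive measure. By recurrence, we find $\omega$ and $j\geq1$ such that $\omega,S^j\omega\in\mathcal{U}_Y$ and $M_\omega$ has transcendence degree $s$.

Shifting indices identifies $L_{S^j\omega}$ with $L_\omega$, the field $M_{S^j\omega}$ with $M_\omega$, and $y_{S^j\omega}$ with $y'=(y_{k+j})_k$. We obtain generic points $(y',\xi')$ and $(y_\omega,\xi)$ of $Y$, where both $\xi'$ and $\xi$ are transcendence bases of $M_\omega$. Some $\kk$-automorphism $\theta$ of $L_\omega$ maps the first point to the second. Then $\theta(y')=f^j(y')$ and $\theta(M_\omega)=M_\omega$. Lemma \ref{chow} gives a factor, contrary to Proposition \ref{nofactor}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The idea is that a passage of $B_{k+j}$ through a wandering critical divisor can be read off from a tangency of $B_k$. So it occurs at all points of a fibre of $B_{k+j}\to B_k$ simultaneously, and this will force the fibres to be small.

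\medskip\noindent\textbf{Step 1: a sequence of divisors.}
By Lemma \ref{wander}, some critical divisor is not preperiodic. Let $\mathcal{G}$ be its grand orbit in the set of prime divisors. There is a \emph{level} function $\mathcal{G}\to\mathbb{Z}$ that $f$ increases by one. We normalize it so that the lowest level of a critical member is $0$. Then no member of level at most $0$ is postcritical.

Choose $l_0$ larger than the levels of all critical members, and so large that their forward orbits have merged at level $l_0$. For $l\geq l_0$, let $P_l$ be their common image of level $l$. For $i\geq0$, let $R_i$ be the sum of the members of level $-i$ whose forward orbit contains a critical divisor. These are nonzero divisors without common components, and $f^*R_i=R_{i+1}$. We may assume that they are defined over $K$. For $i\leq j-l_0$, the divisor $R_i$ consists exactly of the components of $f^{-j}(P_{j-i})$ along which $f^j$ is ramified.

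For $I\subseteq\NN$, let $\Xi_I$ be the group of functions whose divisor is an integral combination of the $R_i$ with $i\in I$. Let $\rho$ be the rank of the class group of $X$ over $K$. Then $\Xi_I/\kk^\times$ has rank at least $|I|-\rho$.

By Lemmas \ref{xi} and \ref{chow}, the field $M(\Xi_\NN)$ has transcendence degree $N$. So there are $r\geq1$ and algebraically independent functions $\eta_1,\dots,\eta_N$, each a quotient of two terms of a minimal relation in $\Xi_{[0,r)}$. Put
$$Q=\max_{0\leq a\leq N+\rho}\big[\kk(X):\kk(\eta_1\circ f^{ar},\dots,\eta_N\circ f^{ar})\big].$$
Fix $j\geq l_0+(N+\rho+1)r$ and put $I=[0,j-l_0]$. Fix an ultrafilter $\omega$ such that Lemmas \ref{generic}, \ref{flat} and \ref{small} hold for all its shifts. We shall prove that $\lim_\omega\delta_{k+j}/\delta_k\leq Q$. All estimates below are taken along $\omega$.

\medskip\noindent\textbf{Step 2: zeros and poles are constant on most fibres.}
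Call $b\in B_k$ \emph{ordinary} if the following conditions hold.
\begin{enumerate}
\item The map $B_{k+j}\to B_k$ is unramified over $b$.
\item The point $\varphi_k(b)$ is not a singular point of $X$, nor of any $P_{j-i}$ with $i\in I$.
\item The map $\varphi_{k+j}$ is not tangent to $\bigcup_{i\in I}f^{-j}(P_{j-i})$ at any point over $b$.
\end{enumerate}
The divisors in (iii) have level at most $0$. By Lemma \ref{flat} for $\omega$ and $S^j\omega$, all but $o(D_k)$ points are ordinary.

Let $b$ be ordinary with $\varphi_k(b)\in P_{j-i}$, and let $b'\in B_{k+j}$ lie over $b$. Then $\varphi_{k+j}(b')$ lies on exactly one component of $f^{-j}(P_{j-i})$. The ramification index of $f^j$ along this component equals $\mathrm{ord}_b\,\varphi_k^*P_{j-i}$. Thus, for every ordinary $b$, every $b'$ over it and every $i\in I$,
$$\varphi_{k+j}(b')\in R_i\iff\mathrm{ord}_b\,\varphi_k^*P_{j-i}\geq2.$$
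The right side does not involve $b'$, and the intersection on the left is transverse. So for $\xi\in\Xi_I$, the function $\xi\circ\varphi_{k+j}$ has the same order at all points over an ordinary point.

\medskip\noindent\textbf{Step 3: functions with few zeros.}
Let $\EE_k'$ be the Galois closure of $\EE_{k+j}/\EE_k$. Its degree over $\EE_k$ and its genus are bounded in terms of $j$. The ultraproduct $G$ of the Galois groups is a finite group acting on the ultraproduct $\EE'$ of the $\EE_k'$.

Put $y'=(y_{k+j})_k\in X(\EE')$. Its $G$-orbit has exactly $\lim_\omega\delta_{k+j}/\delta_k$ elements. Each $\sigma y'$ satisfies $f^j(\sigma y')=y_\omega$, so it is a generic point of $X$ with coordinates in $L_\omega$.

Let $U$ be the group of nonzero elements of $\EE'\cap L_\omega$ whose components have $o(D_k)$ distinct zeros and poles. We claim that $U/\kk^\times$ has rank at most $N$. Otherwise, as in Lemma \ref{xi}, some elements of $U$ would satisfy a minimal relation. By \eqref{BM}, the quotients of this relation would lie in $M_\omega\setminus\kk$, which is empty.

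By Step 2, for $\xi\in\Xi_I$ and $\sigma\in G$ we have
$$u_\sigma(\xi):=\xi(\sigma y')/\xi(y')\in U.$$
Let $\Xi'$ be the kernel of the homomorphism $\Xi_I\to U/\kk^\times$ given by $\xi\mapsto\prod_\sigma u_\sigma(\xi)$. Then $\Xi_I/\Xi'$ has rank at most $N$. For $\xi\in\Xi'$, the element $\xi(y')^{|G|}$ is $G$-invariant. So every $u_\sigma(\xi)$ is a root of unity, and in particular a constant.

\medskip\noindent\textbf{Step 4: most of the divisors are invariant.}
Let $Y_\sigma$ be the normalization of the closure of $(y',\sigma y')$ in $X\times X$. Its projections $p_1,p_2$ are finite and surjective, and $f^jp_1=f^jp_2$. Call $i\in I$ \emph{good} if $p_1^*R_i=p_2^*R_i$ on $Y_\sigma$ for every $\sigma\in G$.

For $\xi\in\Xi'$ we have $p_1^*\mathrm{div}(\xi)=p_2^*\mathrm{div}(\xi)$. The map $f^jp_1$ sends every component of $p_1^*R_i$ and of $p_2^*R_i$ onto $P_{j-i}$, and these images are distinct for distinct $i$. Hence every index occurring in $\mathrm{div}(\xi)$ is good.

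If the set $I'$ of indices that are not good had more than $N+\rho$ elements, then $\Xi_{I'}/\kk^\times$ would have rank greater than $N$. So $\Xi_{I'}\cap\Xi'$ would contain a nonconstant function, which is impossible. Therefore one of the intervals $I_a=[ar,(a+1)r)$ with $0\leq a\leq N+\rho$ consists of good indices.

\medskip\noindent\textbf{Step 5: conclusion.}
For $\xi\in\Xi_{I_a}$, the function $u_\sigma(\xi)$ has no zeros or poles on the normal projective variety $Y_\sigma$, so it is constant. Let $\xi_1+\cdots+\xi_s=0$ be a minimal relation in $\Xi_{I_a}$. Evaluating it at $\sigma y'$ gives
$$\sum_lu_\sigma(\xi_l)\,\xi_l(y')=0.$$
By minimality, the constants $u_\sigma(\xi_l)$ are all equal. So the quotients of the relation take the same values at $y'$ and at $\sigma y'$.

This applies to the algebraically independent functions $\eta_1\circ f^{ar},\dots,\eta_N\circ f^{ar}$. Hence all the points $\sigma y'$ lie in one geometric generic fibre of a rational map $X\dashrightarrow\mathbb{A}^N$ of degree at most $Q$. We conclude that $\lim_\omega\delta_{k+j}/\delta_k\leq Q$ for almost every $\omega$.

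The number $Q$ does not depend on $j$, so this contradicts \eqref{growth} for large $j$. There is therefore no counterexample, and Theorem \ref{main} is proved. \qed

\end{document}
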